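\documentclass{amsart}
\usepackage[english]{babel}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbf Z}
\newcommand{\Fp}{\mathbf F_p}
\newcommand{\PP}{\mathbf P}
\newcommand{\OO}{\mathcal O}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\Tors}{\operatorname{Tors}}
\newcommand{\cris}{\mathrm{cris}}
\newcommand{\et}{\textnormal{\'et}}
\newcommand{\ev}{\operatorname{ev}}
\renewcommand{\phi}{\varphi}

\title{On the unit-root cohomology of separably rationally connected varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a smooth projective separably rationally connected variety over an
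algebraically closed field of characteristic $p>0$. We prove that
$H^i_{\et}(X,\Fp)=0$ for every $i>0$. Thus the integral crystalline cohomology
of $X$, torsion included, has no unit-root part in positive degrees. If $X$ is
ordinary or Frobenius split, it follows that $H^i(X,\OO_X)=0$ for all $i>0$ and
that the Brauer group determines the crystalline Artin--Mumford invariant. The
proof deforms configurations of very free curves to cyclic covers of the line.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $k$ is an algebraically closed field of characteristic $p>0$, its
ring of Witt vectors is $W$, and $F$ is the absolute Frobenius. A projective
variety $X/k$ is \emph{separably rationally connected} if its smooth locus
contains a very free rational curve, that is, a morphism
$w\colon\PP^1\to X^{\mathrm{sm}}$ with $w^*T_X$ ample. Separably unirational
smooth projective varieties have this property.

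Pagano and Valloni \cite{PV} proved that $\Tors H^3_{\cris}(X/W)$ is a
birational invariant of smooth projective varieties. It is the crystalline
counterpart of the invariant of Artin and Mumford \cite{AM}. To use such an
invariant in the rationality problem, one wants to know which torsion can occur
on a separably rationally connected variety. Over $\mathbf C$, Hodge symmetry
gives $H^i(X,\OO_X)=0$ for $i>0$, and the Artin--Mumford invariant is then the
Brauer group. In characteristic $p$ it is a well-known question whether this
vanishing persists. Esnault's theorem \cite{Esnault} says that the slopes of
$H^i_{\cris}(X/W)[1/p]$ are at least $1$ for $i>0$, but it does not see torsion.

The space $H^i(X,\OO_X)$ is the direct sum of a part on which $F$ is bijective
and a part on which $F$ is nilpotent. The first part is
$H^i_{\et}(X,\Fp)\otimes k$, and it controls the unit-root part of integral
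crystalline cohomology. We show that it vanishes in every degree and every
dimension.

\begin{thm}\label{thm: main}
Let $X$ be a smooth projective separably rationally connected variety over $k$.
Then
\[
H^i_{\et}(X,\Fp)=0\qquad\text{for all }i>0.
\]
Equivalently, $F$ acts nilpotently on $H^i(X,\OO_X)$ for all $i>0$.
\end{thm}

\begin{cor}\label{cor: crystalline}
Let $X$ be as in Theorem~\ref{thm: main}.
\begin{enumerate}[label=(\roman*)]
\item For $i>0$, Frobenius is topologically nilpotent on $H^i_{\cris}(X/W)$.
In particular it is nilpotent on the torsion submodule.
\item If $X$ is ordinary in the sense of Bloch--Kato, or Frobenius split, then
$H^i(X,\OO_X)=0$ for all $i>0$, and
\[
\Tors H^3_{\cris}(X/W)\simeq
\bigl(\Br(X)[p^\infty]/\Br(X)[p^\infty]_{\mathrm{div}}\bigr)\otimes_{\Z_p}W.
\]
\end{enumerate}
\end{cor}

Call a proper $k$-scheme \emph{$\Fp$-acyclic} if it is non-empty and connected,
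and its \'etale cohomology with coefficients in $\Fp$ vanishes in positive
degrees. Acyclicity passes to two kinds of schemes that can be very singular.

\begin{thm}\label{thm: fibres}
The following schemes are $\Fp$-acyclic:
\begin{enumerate}[label=(\roman*)]
\item every closed fibre of a flat projective morphism from a smooth variety to
a smooth curve, if the geometric generic fibre is smooth and separably
rationally connected;
\item the fixed locus of a finite $p$-group acting on a smooth projective
separably rationally connected variety.
\end{enumerate}
\end{thm}

We do not settle the vanishing of $H^i(X,\OO_X)$ for arbitrary $X$ as in
Theorem~\ref{thm: main}. Our argument applies a power of Frobenius, so it says
nothing about the nilpotent part.

\subsection{Strategy of the proof}
Fix $n\geq1$ and $\eta\in H^n(X,\OO_X)$. We use the cyclic covers of the line
\begin{equation}\label{eq: curve}
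y^m=b_0^m+\sum_{i=1}^N\frac{b_i^m}{z-c_i},
\qquad b=(b_0:\dots:b_N)\in P=\PP^N,
\end{equation}
where $m>N\gg n$. Put $L=\OO_P(1)$. Given a family of such curves over a base
$S\to P$ and a map from its total space to $X$, we can integrate $\eta$ along
the fibres against $dz/y$. Since $y$ is a section of $L$, the result is a class
\[
\vartheta(\eta)\in H^n(S,L^{-1}).
\]
The inequality $m>N$ ensures that $dz/y$ stays regular on \emph{every}
degeneration of the curve. Hence $\vartheta(\eta)$ extends to a
compactification of $S$, where the negativity of $L^{-1}$ can be used. We need
this for finite diagrams $S_\bullet$ of bases, as well as for a single base.
The families allowed are called \emph{models}; see
Definition~\ref{def: model}.

\begin{prop}\label{prop: vanishing}
Let $Z_\bullet\to S_\bullet$ be a diagram of models with a morphism from
$Z_\bullet$ to a projective scheme $X$. Suppose that each $S_a$ is smooth and
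quasi-projective, and is flat over a linear subspace of $P$ of dimension at
least $2n+1$. Then for every $\eta\in H^n(X,\OO_X)$ we have
$F^e\vartheta(\eta)=0$ for $e\gg0$.
\end{prop}

At $b=(1:0:\dots:0)$, the curve \eqref{eq: curve} degenerates to a grid of $m$
horizontal and $N$ vertical lines. Send the first horizontal line to a variable
point $x\in X$, and send all the other lines to a base point $x_0$. On this
configuration $\vartheta(\eta)$ is just $\eta$, viewed as a class in the
variable $x$. Inserting very free curves at the nodes turns the configuration
into an unobstructed map, which deforms along with $b$.

These curves can only be chosen locally on $X$. We therefore place different
choices at different vertical lines, and organize the resulting deformation
spaces in a diagram. Write $X^\circ\subseteq X^{\mathrm{sm}}$ for the open set
swept out by very free curves. It equals $X$ when $X$ is smooth.

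\begin{prop}\label{prop: construction}
Let $X$ be a projective separably rationally connected variety. There are a
diagram of models $Z_\bullet\to S_\bullet$ and a morphism $Z_\bullet\to X$
satisfying the hypotheses of Proposition~\ref{prop: vanishing}, and a diagram
$U_\bullet$ with morphisms $U_\bullet\to S_\bullet$ and
$\ev\colon U_\bullet\to X^\circ$, such that:
\begin{enumerate}[label=(\roman*)]
\item $L$ is trivial on $U_\bullet$, and $\vartheta(\eta)$ pulls back to
$\pm\ev^*\eta$ for all $\eta\in H^n(X,\OO_X)$;
\item the map $\ev^*\colon H^n(X^\circ,\OO)\to H^n(U_\bullet,\OO)$ is injective.
\end{enumerate}
\end{prop}

Together, the two propositions show that a power of Frobenius kills $\eta$ on
$X^\circ$. Resolution of singularities is not used, apart from semistable
reduction of curves over a discrete valuation ring.

\subsection*{Previous works.}
The case $i=1$ of Theorem~\ref{thm: main} is known in stronger forms. The
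fundamental group of a smooth projective rationally chain connected variety has
order prime to $p$ \cite{CL}. In the separably rationally connected case the
fundamental group is trivial, by an argument of Koll\'ar based on
\cite{GHS,dJS} (see \cite{Debarre}), and $H^1(X,\OO_X)=0$ \cite{Gounelas}.
Esnault's theorem determines the Euler characteristic of $H^*_{\et}(X,\Fp)$,
and with these facts it gives Theorem~\ref{thm: main} in dimension at most
three. If the diagonal of $X$ has a decomposition with denominator prime to
$p$, then the correspondence action of \cite{CR} kills all the groups
$H^i(X,\OO_X)$ with $i>0$. That argument is unavailable precisely when there
is a $p$-primary obstruction to stable rationality of Artin--Mumford type, or a
subtler one of the same kind.

The idea of adding free rational curves to a curve, so that it can follow a
prescribed deformation of its source, goes back to Graber, Harris and Starr
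\cite{GHS}. Tian and Xu \cite{TX} recently used it to kill cohomology classes of
degrees two and three with coefficients prime to $p$. They transgress a class
along loops of very free curves and then move in a one-parameter family of
genus one curves. Here the family has a base of large dimension, and positivity
replaces monodromy.

The Hodge line spanned by $dz/y$ is the one studied by Deligne and Mostow
\cite{DM}. The use of duality and Frobenius in Section~\ref{sec: vanishing}
follows a familiar pattern; compare \cite{HL}. Gluing local choices by placing
them at different points of a curve is reminiscent of the Ran space arguments
in \cite{Gaitsgory}.

\subsection*{Outline of the paper}
Section~\ref{sec: covers} introduces models and constructs $\vartheta(\eta)$.
Proposition~\ref{prop: vanishing} is proved in Section~\ref{sec: vanishing} and
Proposition~\ref{prop: construction} in Section~\ref{sec: very free}. In
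Section~\ref{sec: final} we deduce Theorem~\ref{thm: main} and its
consequences. Two lemmas of homological algebra are proved in the appendix.

\section{Cyclic covers and their models}\label{sec: covers}

\subsection{The family of curves}
Fix $n\geq1$ and put $N=(n+1)(2n+1)$. Choose an integer $m>N$ prime to $p$ and
distinct elements $c_1,\dots,c_N\in k$. Let $P=\PP^N$ with coordinates
$b_0,\dots,b_N$, let $L=\OO_P(1)$, and set
\[
q(z)=\prod_{i=1}^N(z-c_i),\qquad
f(z)=q(z)\Bigl(b_0^m+\sum_{i=1}^N\frac{b_i^m}{z-c_i}\Bigr).
\]
We regard $q$ and $f$ as binary forms of degree $N$, the second with
coefficients in $H^0(P,L^m)$. The functions $1$ and $(z-c_i)^{-1}$ are linearly
independent, so $f$ is a non-zero form at every point of $P$.

Let $\Gamma\subset\PP^1\times\PP(\OO_P\oplus L)$ be the hypersurface
$q(z)y^m=f(z)$, where $y$ is the coordinate on the total space of $L$. Let
$\Gamma^\circ\subset\Gamma$ be the part lying over the open set
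$\{qf\neq0\}\subset\PP^1\times P$. It is a $\mu_m$-torsor over that open set,
hence smooth over $P$, and on it $y$ is a nowhere vanishing section of $L$.

For a geometric point $b$ of $P$, let $C_b$ be the smooth projective curve,
possibly disconnected, containing $\Gamma^\circ_b$ as a dense open subset.
Write $\omega=\omega_{\PP^1}$. Pulling back a differential and dividing it by
$y$ defines a homomorphism
\begin{equation}\label{eq: dz over y}
dz/y\colon z^*\omega\longrightarrow\omega_{C_b}\otimes L_b^{-1}.
\end{equation}
It is regular. Indeed, at a point of $C_b$ with ramification index $e$, the
pullback of a generator of $\omega$ vanishes to order at least $e-1$, whereas
$\operatorname{ord}(y)\leq eN/m<e$. Composing with the sum of the trace maps of
the components of $C_b$ gives
\[
\lambda_b\colon H^1(C_b,z^*\omega)\longrightarrow L_b^{-1}.
\]

\subsection{Models}

\begin{defn}\label{def: model}
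Let $S$ be a normal Noetherian scheme over $P$. A \emph{model} over $S$ is a
flat projective morphism $\pi\colon Z\to S$ with one-dimensional fibres,
together with an $S$-morphism $g\colon Z\to\Gamma_S$, such that:
\begin{enumerate}[label=(\alph*)]
\item $g$ is an isomorphism over an open subset of $\Gamma^\circ_S$ that is
dense in every fibre of $\Gamma^\circ_S\to S$;
\item every geometric generic fibre of $\pi$ is identified by $g$ with the
corresponding curve $C_b$.
\end{enumerate}
A morphism of models is a compatible pair of morphisms $S\to S'$ and
$Z\to Z'$ commuting with the maps to $P$ and to $\Gamma$.
\end{defn}

The special fibres of a model may be non-reduced and may have additional
components. If $s$ is a geometric point of $S$ over $b$, the generic inverse of
$g$ extends to a unique morphism $\nu_s\colon C_b\to Z_s$. Put
\[
\lambda_s=\lambda_b\circ\nu_s^*\colon H^1(Z_s,z^*\omega)\longrightarrow L_b^{-1}.
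\]
If $K$ is the residue field of a generic point of $S$, then $Z_K$ is smooth,
and \eqref{eq: dz over y} defines the corresponding functional $\lambda_K$
already over $K$. The next lemma shows that these functionals vary
continuously. This is where $m>N$ is essential.

\begin{lemma}\label{lemma: trait}
Let $R$ be a complete discrete valuation ring over $P$, with fraction field $K$
and algebraically closed residue field $\kappa$. Let $Z$ be a model over $R$
and let $\xi\in H^1(Z,z^*\omega)$. Then $\lambda_K(\xi)$ belongs to
$L^{-1}\otimes R$, and its reduction is $\lambda_\kappa(\xi)$.
\end{lemma}

\begin{proof}
Trivialize $L$ over $R$. We may replace $K$ by a finite extension. We can thus
assume that $f$ is a product of linear forms over $R$. By semistable reduction
(see \cite{Liu}), we can also assume that there is a normal semistable curve
$Z'/R$ with a morphism $Z'\to Z$ that is an isomorphism on generic fibres.
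Consider $dz/y$ as a rational homomorphism
\[
\psi\colon z^*\omega\dashrightarrow\omega_{Z'/R}.
\]
It is regular on the generic fibre. We study it at the generic point of a
component $E$ of the special fibre. The local ring there is a discrete
valuation ring with valuation $v$. Since the special fibre is reduced, a
uniformizer $\varpi$ of $R$ satisfies $v(\varpi)=1$.

Suppose first that $z$ is non-constant on $E$. Then the generic point of $E$
lies over a generic point of $\Gamma^\circ_\kappa$. Near such a point
$Z\to\Gamma_R$ is an isomorphism and $Z$ is smooth over $R$, so $Z'\to Z$ is an
isomorphism as well. Hence $\psi$ is regular along $E$ and reduces to
\eqref{eq: dz over y}. Moreover, $C_\kappa$ is the normalization of the union
of these components.

Suppose now that $z$ contracts $E$. Choose a coordinate $t$ on $\PP^1_R$ with
$v(t)>0$. Since $f$ is non-zero modulo $\varpi$, each of its $N$ linear factors
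is either a unit along $E$, or a unit times $t-\alpha$ with
$\alpha\in\varpi R$. Among these elements $\alpha$ together with $0$, choose one
for which $a=v(t-\alpha)$ is largest. Then $a>0$ and $v(f)\leq Na$. As
$v(q)\geq0$, we obtain
\[
v(y)=\frac{v(f)-v(q)}{m}\leq\frac{Na}{m}<a.
\]
On the other hand, $t-\alpha=\varpi^au$ with $u$ regular along $E$, so
$dt=\varpi^a\,du$ lies in $\varpi^a\omega_{Z'/R}$. Therefore $dt/y$ is regular
along $E$ and vanishes on $E$.

By normality, $\psi$ is regular on $Z'$. It follows that
$\lambda_K(\xi)=\operatorname{Tr}_{Z'/R}\psi(\xi)$ lies in $R$. Let
$\nu'\colon C_\kappa\to Z'_\kappa$ be the natural map. The reduction of $\psi$
agrees at all generic points, and hence everywhere, with the composite
\[
z^*\omega\longrightarrow\nu'_*\nu'^*z^*\omega
\xrightarrow{\ dz/y\ }\nu'_*\omega_{C_\kappa}\longrightarrow\omega_{Z'_\kappa}.
\]
Trace maps are compatible with base change and with the last arrow. The
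composite $C_\kappa\to Z'_\kappa\to Z_\kappa$ is $\nu_\kappa$. Hence the
reduction of $\lambda_K(\xi)$ is $\lambda_\kappa(\xi)$.
\end{proof}

\begin{prop}\label{prop: trace}
For every model $\pi\colon Z\to S$ there is a unique homomorphism
\[
\lambda_Z\colon R^1\pi_*(z^*\omega)\longrightarrow L^{-1}|_S
\]
whose fibre at each geometric point $s$ is $\lambda_s$. These homomorphisms
are compatible with all morphisms of models.
\end{prop}

\begin{proof}
The sheaf $R^1\pi_*(z^*\omega)$ commutes with base change, since the fibres
are curves. We may assume that $S$ is integral, with function field $K$. Every
non-generic point of $S$ is the centre of a discrete valuation of $K$. The
corresponding valuation ring has an extension $R$ as in
Lemma~\ref{lemma: trait}, and the base change of $Z$ to $R$ is a model.

Apply the lemma to the points of codimension one. As $S$ is normal, it shows
that $\lambda_K$ extends to a homomorphism $\lambda_Z$ on $S$. Applied to an
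arbitrary point $s$, it shows that the fibre of $\lambda_Z$ is $\lambda_s$.

Homomorphisms to a line bundle on a reduced scheme are determined by their
fibres. This gives uniqueness. It also gives the compatibility, because for a
morphism of models sending $s$ to $s'$, the composite $C_b\to Z_s\to Z'_{s'}$
is $\nu_{s'}$.
\end{proof}

\subsection{The class \texorpdfstring{$\vartheta(\eta)$}{theta}}
A \emph{diagram} of schemes, or of models, is a functor $a\mapsto S_a$ on a
finite partially ordered set. Sheaves and cohomology on a diagram are those of
its total Zariski topos, so that
\[
R\Gamma(S_\bullet,\mathcal F)=R\varprojlim_a R\Gamma(S_a,\mathcal F_a).
\]
Higher direct images along a morphism of diagrams with the same index set are
computed term by term. We view a single scheme as a constant diagram.

Let $\pi\colon Z_\bullet\to S_\bullet$ be a diagram of models and
$\phi\colon Z_\bullet\to X$ a morphism. Let $h\in H^1(\PP^1,\omega)$ be the
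class of trace one. The complex $R\pi_*(z^*\omega)$ lies in degrees at most
one, so it maps to $R^1\pi_*(z^*\omega)[-1]$. By
Proposition~\ref{prop: trace}, the maps $\lambda_{Z_a}$ form a homomorphism of
sheaves on $S_\bullet$. For $\eta\in H^n(X,\OO_X)$, define $\vartheta(\eta)$ to
be the image of $\phi^*\eta\cup z^*h$ under
\[
H^{n+1}(Z_\bullet,z^*\omega)\longrightarrow
H^n\bigl(S_\bullet,R^1\pi_*(z^*\omega)\bigr)
\xrightarrow{\ \lambda\ }H^n(S_\bullet,L^{-1}).
\]
The class $\vartheta(\eta)$ is compatible with pullback along any morphism of
diagrams of models that commutes with the maps to $X$.

\section{Vanishing after Frobenius}\label{sec: vanishing}

We first compactify. No control on the singularities of the compactification
will be needed beyond normality.

\begin{lemma}\label{lemma: compactification}
Let $Z_\bullet\to S_\bullet$ be a diagram of models with all $S_a$
quasi-projective over $k$, and let $Z_\bullet\to X$ be a morphism to a
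projective scheme. These data extend to a diagram of models
$\overline Z_\bullet\to\overline S_\bullet$ and a morphism
$\overline Z_\bullet\to X$, where each $\overline S_a$ is projective, contains
$S_a$ as a dense open subset, and $\overline Z_a|_{S_a}=Z_a$.
\end{lemma}

\begin{proof}
We use descending induction on the index set. Suppose that the construction has
been made for all $a'>a$. Choose a closed immersion of $Z_a$ in
$S_a\times\PP^M$, and put
\[
Y=\PP^M\times\Gamma\times X\times\prod_{a'>a}\overline Z_{a'}.
\]
Then $Z_a$ is a closed subscheme of $S_a\times Y$ flat over $S_a$, so it defines
a morphism $S_a\to\operatorname{Hilb}(Y)$. Choose a projective compactification
$S_a^c$ of $S_a$. Let $\overline S_a$ be the normalization of the closure of
$S_a$ in
\[
S_a^c\times P\times\operatorname{Hilb}(Y)\times\prod_{a'>a}\overline S_{a'},
\]
and let $\overline Z_a$ be the pullback of the universal subscheme. The
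projections of $Y$ give maps from $\overline Z_a$ to $\Gamma$, to $X$ and to the
$\overline Z_{a'}$. By flatness, $Z_a$ is schematically dense in
$\overline Z_a$. Hence all the required identities between these maps hold.

It remains to check condition (a) of Definition~\ref{def: model}. The fibres of
$\overline Z_a\to\overline S_a$ are curves, so $g$ has finite fibres over the
generic points of the fibres of $\Gamma^\circ_{\overline S_a}\to\overline S_a$.
Being proper, $g$ is finite over an open set
$\Omega\subseteq\Gamma^\circ_{\overline S_a}$ containing all these points.

By flatness, the associated points of $\overline Z_a$ are the generic points of
its smooth generic fibres. Thus $g^{-1}(\Omega)$ is reduced and maps
birationally to $\Omega$. Finally, $\Omega$ is smooth over $\overline S_a$,
hence normal. So $g^{-1}(\Omega)\to\Omega$ is an isomorphism.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop: vanishing}]
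By Lemma~\ref{lemma: compactification}, the class $\vartheta(\eta)$ is the
restriction of a class
$\overline\vartheta\in H^n(\overline S_\bullet,L^{-1})$. Let
$\beta_a\colon\overline S_a\to P$ be the structure maps, and put
\[
\mathcal G=R\varprojlim_a R\beta_{a*}\OO_{\overline S_a}.
\]
This is a bounded complex on $P$ with coherent cohomology sheaves in degrees
$\geq0$. By the projection formula,
\[
F^e\overline\vartheta\in H^n(\overline S_\bullet,L^{-p^e})
=H^n\bigl(P,\mathcal G(-p^e)\bigr).
\]
Lemma~\ref{lemma: Serre} gives a closed subset $\Sigma\subset P$ of dimension at
most $n$ such that, for $e\gg0$, this class vanishes over $P\setminus\Sigma$.

Let $\Sigma_a\subset S_a$ be the inverse image of $\Sigma$. We have shown that
$F^e\vartheta(\eta)$ vanishes on $S_\bullet\setminus\Sigma_\bullet$. By the
flatness hypothesis, $\Sigma_a$ has codimension at least $(2n+1)-n=n+1$ in
$S_a$. Since $S_a$ is smooth, $R\Gamma_{\Sigma_a}(S_a,L^{-p^e})$ lies in degrees
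$\geq n+1$. The same is then true of the derived limit over $a$. Therefore
\[
H^n(S_\bullet,L^{-p^e})\longrightarrow
H^n(S_\bullet\setminus\Sigma_\bullet,L^{-p^e})
\]
is injective, and $F^e\vartheta(\eta)=0$.
\end{proof}

\section{Very free curves on the grid}\label{sec: very free}

In this section we prove Proposition~\ref{prop: construction}. Let $X$ be a
projective separably rationally connected variety. We use the following facts
from \cite[IV.3.9 and IV.3.9.4]{Kollar}.
\begin{itemize}
\item The union $X^\circ$ of the very free curves in $X^{\mathrm{sm}}$ is open,
and any two of its points lie on one such curve.
\item A rational curve in $X^{\mathrm{sm}}$ that meets $X^\circ$ is contained in
$X^\circ$. If $X$ is smooth, then $X^\circ=X$.
\end{itemize}

Fix $x_0\in X^\circ$. For every $x\in X^\circ$ there is a very free map $w$ with
$w(0)=x$ and $w(\infty)=x_0$. For $x=x_0$, precompose a very free map with a
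suitable double cover of $\PP^1$. Every very free map satisfies
\begin{equation}\label{eq: very free}
H^1\bigl(\PP^1,w^*T_X(-0-\infty)\bigr)=0.
\end{equation}
Hence evaluation at $0$ is smooth on the scheme of very free maps with
$w(\infty)=x_0$. Taking a finite disjoint union of affine open subsets, we
obtain a smooth affine scheme $U$ of finite type parametrizing such maps, with
\[
\ev\colon U\longrightarrow X^\circ,\qquad w\longmapsto w(0),
\]
smooth and surjective. Fix also $w_0\in U(k)$ with $w_0(0)=x_0$.

\subsection{Inserting lines at the nodes}
Partition $\{1,\dots,N\}$ into $n+1$ blocks of size $2n+1$, numbered by
$1,\dots,n+1$. For a non-empty subset $I\subseteq\{1,\dots,n+1\}$, let $A(I)$ be
the union of the corresponding blocks. Let $\Lambda_I$ be the affine space with
coordinates $u_i,v_i$ for $i\in A(I)$. We map it to $P$ by
\[
b_0=1,\qquad b_i=u_iv_i\ \text{ for }i\in A(I),\qquad b_i=0\ \text{ otherwise}.
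\]
This morphism is flat over a linear subspace of dimension at least $2n+1$. For
$I\subseteq J$, we regard $\Lambda_I$ as a coordinate subspace of $\Lambda_J$.

Let $T_I\subset\Lambda_I\times\PP^1_z\times\prod_{i\in A(I)}\PP^1_{t_i}$ be
defined by the bihomogeneous forms of the equations
\[
t_i(z-c_i)=u_i^m,\qquad i\in A(I).
\]
Since the $c_i$ are distinct, $T_I\to\Lambda_I$ is a flat family of nodal trees.
When $u_i=0$, the fibre contains a line with coordinate $t_i$, attached at
$t_i=0$ to the point $z=c_i$. The loci $D_i=\{t_i=\infty\}$ are disjoint
sections contained in the smooth locus.

Let $Z_I\subset T_I\times\PP^1_y$ be the zero scheme of
\[
y^m-1-\sum_{i\in A(I)}v_i^mt_i,
\]
viewed as a section of $\OO(\sum D_i)\boxtimes\OO(m)$. This section does not
vanish identically on any component of a fibre of
$T_I\times\PP^1_y\to\Lambda_I$, as one sees at $y=\infty$. So $Z_I$ is flat over
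$\Lambda_I$.

The generic fibre of $Z_I$ is the closure of \eqref{eq: curve} in
$\PP^1\times\PP^1$. It is smooth, because the right-hand side of
\eqref{eq: curve} then has only simple zeros and poles. The map
$(z,y)\colon Z_I\to\Gamma_{\Lambda_I}$ is an isomorphism over
$\Gamma^\circ_{\Lambda_I}$. Thus $Z_I$ is a model over $\Lambda_I$.

The fibre $Z_{I,0}$ over the origin is a nodal curve with three kinds of
components:
\begin{itemize}
\item a \emph{horizontal line} $H_\zeta$, with coordinate $z$, for each
$\zeta\in\mu_m$, on which $y=\zeta$;
\item a \emph{vertical line} $D_i\times\PP^1_y$ for each $i\in A(I)$;
\item a \emph{link} $E_{\zeta,i}$, with coordinate $t_i$, for each pair
$(\zeta,i)$. It meets $H_\zeta$ at $t_i=0$ and the $i$-th vertical line at
$t_i=\infty$.
\end{itemize}
The horizontal and vertical lines are pairwise disjoint.

For $I\subseteq J$, setting $t_j=0$ for $j\in A(J)\setminus A(I)$ gives a closed
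immersion
\begin{equation}\label{eq: inclusion}
Z_I\hookrightarrow Z_J|_{\Lambda_I}.
\end{equation}
These immersions are transitive and commute with the maps to $\Gamma$.

\subsection{The diagram of deformation spaces}
Our index set consists of the pairs $(I,J)$ with
$\emptyset\neq I\subseteq J\subseteq\{1,\dots,n+1\}$, ordered by
\[
(I,J)\leq(I',J')\quad\Longleftrightarrow\quad
I\subseteq I'\subseteq J'\subseteq J.
\]
Fix an ample line bundle on $X$. Fix an integer $d_0$ at least $mN$ times the
maximal degree of the maps parametrized by $U$.

Let $S_{I,J}$ be the scheme of pairs $(s,\phi)$, where $s\in\Lambda_I$ and
$\phi\colon Z_{J,s}\to X^{\mathrm{sm}}$ is a morphism of degree at most $d_0$
such that
\begin{equation}\label{eq: unobstructed}
H^1(Z_{J',s},\phi^*T_X)=0\qquad\text{for all $J'$ with }
I\subseteq J'\subseteq J.
\end{equation}
It is an open subscheme of a relative Hom scheme, and it is quasi-projective.
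The obstructions to deforming $\phi$ along a deformation of $s$ lie in
$H^1(Z_{J,s},\phi^*T_X)$, which vanishes. So $S_{I,J}\to\Lambda_I$ is smooth.
In particular $S_{I,J}$ is smooth, and it is flat over a linear subspace of $P$
of dimension at least $2n+1$.

Put $Z_{I,J}=Z_I\times_{\Lambda_I}S_{I,J}$. This is a model over $S_{I,J}$. By
\eqref{eq: inclusion}, the universal morphism restricts to a morphism
$Z_{I,J}\to X$.

If $(I,J)\leq(I',J')$, then restricting $\phi$ to $Z_{J',s}$ defines a morphism
$S_{I,J}\to S_{I',J'}$. The immersion $Z_I\hookrightarrow Z_{I'}|_{\Lambda_I}$
lifts it to a morphism of models, which commutes with the maps to $X$. We obtain
a diagram of models $Z_\bullet\to S_\bullet$ and a morphism $Z_\bullet\to X$
satisfying the hypotheses of Proposition~\ref{prop: vanishing}.

\subsection{The configurations over the origin}
Let $U_{I,J}=U^J$ be the fibre power of $U$ over $X^\circ$ indexed by $J$. The
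projections make these schemes into a diagram $U_\bullet$, with a morphism
$\ev\colon U_\bullet\to X^\circ$.

Let $(w_j)_{j\in J}$ be a point of $U^J$ over $x\in X^\circ$. Define
$\phi\colon Z_{J,0}\to X^{\mathrm{sm}}$ as follows:
\begin{itemize}
\item on $H_1$ it is constant with value $x$;
\item on the other horizontal lines and on the vertical lines it is constant
with value $x_0$;
\item on $E_{1,i}$ it is $w_j$, where $j$ is the block containing $i$;
\item on $E_{\zeta,i}$ with $\zeta\neq1$ it is $w_0$.
\end{itemize}
These maps agree at the nodes, and the definition makes sense in families over
$U^J$. The degree of $\phi$ is at most $d_0$.

To check \eqref{eq: unobstructed}, let $G\subset Z_{J',0}$ be the disjoint union
of the horizontal and vertical lines. There is an exact sequence
\[
0\longrightarrow\bigoplus_{\zeta,i}\phi^*T_X|_{E_{\zeta,i}}(-0-\infty)
\longrightarrow\phi^*T_X|_{Z_{J',0}}\longrightarrow\phi^*T_X|_G\longrightarrow0.
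\]
The first term has no $H^1$ by \eqref{eq: very free}. The last term is a
trivial bundle on a disjoint union of lines, so it has no $H^1$ either. We thus
obtain a morphism of diagrams $U_\bullet\to S_\bullet$.

\begin{proof}[Proof of Proposition~\ref{prop: construction}]
The diagram $U_\bullet$ lies over the point $b=(1:0:\dots:0)$, where $b_0$
trivializes $L$. At this point $C_b=\coprod_\zeta H_\zeta$. Hence
$C_b\times U_\bullet\to U_\bullet$ is a diagram of models, and the inclusion of
the horizontal lines maps it to $Z_\bullet\to S_\bullet$.

We may therefore compute the pullback of $\vartheta(\eta)$ on
$C_b\times U_\bullet$. On $H_\zeta$ we have $y=\zeta$, and the morphism
$H_\zeta\times U_\bullet\to X$ factors through a morphism
$\phi_\zeta\colon U_\bullet\to X$. Thus, up to a sign that depends only on
conventions,
\[
\vartheta(\eta)|_{U_\bullet}=\sum_{\zeta\in\mu_m}\zeta^{-1}\phi_\zeta^*\eta.
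\]
We have $\phi_1=\ev$. For $\zeta\neq1$ the morphism $\phi_\zeta$ factors through
the point $x_0$, so $\phi_\zeta^*\eta=0$ because $n>0$. This proves (i).

The morphism $U\to X^\circ$ is affine and faithfully flat, so (ii) follows from
Lemma~\ref{lemma: join} with $r=n+1$.
\end{proof}

\section{Proof of the main theorem}\label{sec: final}

We obtain a statement that allows singularities.

\begin{thm}\label{thm: singular}
Let $X$ be a projective separably rationally connected variety and let $n>0$.
Then the image of $H^n(X,\OO_X)\to H^n(X^\circ,\OO_X)$ is killed by a power of
$F$.
\end{thm}

\begin{proof}
Let $\eta\in H^n(X,\OO_X)$, and take the diagrams of
Proposition~\ref{prop: construction}. By Proposition~\ref{prop: vanishing},
$F^e\vartheta(\eta)=0$ for $e\gg0$. Pulling back to $U_\bullet$ and using (i)
gives $\ev^*(F^e\eta)=0$. By (ii), $F^e\eta$ vanishes on $X^\circ$. Since
$H^n(X,\OO_X)$ is finite-dimensional, one value of $e$ works for all $\eta$.
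\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: main}]
For any proper $k$-scheme $Y$, the map $F-1$ is surjective on each
$H^i(Y,\OO_Y)$. The Artin--Schreier sequence therefore gives
\begin{equation}\label{eq: AS}
H^i_{\et}(Y,\Fp)=H^i(Y,\OO_Y)^{F=1}.
\end{equation}
This group vanishes if and only if $F$ is nilpotent on $H^i(Y,\OO_Y)$. If $X$ is
smooth, then $X^\circ=X$, and Theorem~\ref{thm: singular} applies.
\end{proof}

\subsection{Crystalline cohomology}

\begin{proof}[Proof of Corollary~\ref{cor: crystalline}]
The Frobenius of the de Rham complex factors as
$\Omega_X^\bullet\to\OO_X\to\Omega_X^\bullet$. The composite in the other order
is $F$ on $\OO_X$. So for $i>0$ Frobenius is nilpotent on
$H^i_{\mathrm{dR}}(X/k)$, and hence on its subspace $H^i_{\cris}(X/W)/p$. This
proves (i).

If $X$ is ordinary, then $F_*\OO_X/\OO_X$ has no cohomology. If $X$ is Frobenius
split, then $\OO_X$ is a direct summand of $F_*\OO_X$. In both cases $F$ is
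injective on $H^i(X,\OO_X)$, which therefore vanishes for $i>0$.

For the last assertion, let $\mathcal N=\mathcal N^{\geq1}W\Omega_X^\bullet$.
Let $\iota,\phi_{(1)}\colon\mathcal N\to W\Omega_X^\bullet$ be the inclusion and
the divided Frobenius, as in \cite[Section~4]{PV}. The cokernel of $\iota$ is
$\OO_X$, so $\iota$ is an isomorphism on $\mathbb H^2$ and on $\mathbb H^3$.

By \cite[Lemma~4.2]{PV}, the cokernel of $\phi_{(1)}$ has no $\mathbb H^1$, and
its $\mathbb H^2$ embeds in $H^0(X,\Omega^2_X)$. This last group is zero, because
very free curves cover $X$. Hence $\psi=\phi_{(1)}\iota^{-1}$ is bijective on
$H^2_{\cris}(X/W)$ and injective on $H^3_{\cris}(X/W)$. It is then bijective on
the finite-length module $T=\Tors H^3_{\cris}(X/W)$.

By \cite[Lemma~A.5]{PV}, the map $1-\psi$ is surjective on $H^2_{\cris}(X/W)$,
and $T\simeq T^{\psi=1}\otimes_{\Z_p}W$. The fibre of $\iota-\phi_{(1)}$ computes
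the cohomology of $\Z_p(1)$, so
\[
T^{\psi=1}=H^3(X,\Z_p(1))_{\mathrm{tors}}
\simeq\Br(X)[p^\infty]/\Br(X)[p^\infty]_{\mathrm{div}}.
\]
The last isomorphism is the Brauer comparison recalled in
\cite[Section~4.2]{PV}.
\end{proof}

\subsection{Degenerate fibres and fixed loci}

\begin{proof}[Proof of Theorem~\ref{thm: fibres}(i)]
Let $X\to B$ be the morphism and let $c\in B$ be a closed point. We may assume
that the relative dimension is positive. After shrinking $B$, all the other
fibres are smooth and separably rationally connected.

We first reduce to the base $\PP^1$. Choose a finite morphism from the smooth
compactification of $B$ to $\PP^1$ that sends $c$ to $0$ and is \'etale over
$0$, with the whole fibre over $0$ contained in $B$. Over a small neighbourhood
$V$ of $0$, the Weil restriction of $X$ is a projective morphism $Y_V\to V$.

\'Etale locally, $Y_V$ is a fibre product of pullbacks of $X$, of which at most
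one is not smooth over the base. So $Y_V$ is smooth over $k$. Its fibres over
$V\setminus\{0\}$ are smooth and separably rationally connected. Its fibre $Y_0$
is the product of $X_c$ and a smooth projective variety. Extend $Y_V$ to a
projective variety $\rho\colon Y\to\PP^1$.

By \cite{dJS}, the morphism $\rho$ has a section. Apply N\'eron smoothening over
$\PP^1\setminus V$ \cite[Section~3.1]{BLR}, so that this section lies in the
smooth locus of $\rho$. Attaching very free curves in the fibres and smoothing
the resulting comb, as in \cite[Section~2]{GHS}, gives a section in the smooth
locus with ample normal bundle. This section is a very free curve meeting $Y_0$.

The fibre $Y_0$ lies in $Y^{\mathrm{sm}}$, and it is rationally chain connected
by specialization \cite[IV.3.5]{Kollar}. Hence $Y_0\subseteq Y^\circ$. By
Theorem~\ref{thm: singular} and \eqref{eq: AS}, the restriction map
\[
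H^n_{\et}(Y,\Fp)\longrightarrow H^n_{\et}(Y_0,\Fp)
\]
is zero for $n>0$.

This map is also surjective. Indeed, $\rho_*\Fp=\Fp$ has no higher cohomology on
$\PP^1$. By Theorem~\ref{thm: main} and proper base change, the sheaves
$R^n\rho_*\Fp$ with $n>0$ have finite support. The Leray spectral sequence then
identifies $H^n_{\et}(Y,\Fp)$ with the sum of the stalks of $R^n\rho_*\Fp$. So
$Y_0$ is $\Fp$-acyclic, and so is its retract $X_c$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: fibres}(ii)]
This is Smith's argument. By Theorem~\ref{thm: main} and induction on the order
of the group, it suffices to prove the following. If $G=\Z/p$ acts on an
$\Fp$-acyclic projective scheme $Y$, then $Y^G$ is $\Fp$-acyclic.

Let $j\colon Y\setminus Y^G\to Y$ be the inclusion. The direct image of $j_!\Fp$
on $Y/G$ is a constructible sheaf of $\Fp[G]$-modules with free stalks. So
$R\Gamma(Y,j_!\Fp)$ is a perfect complex of $\Fp[G]$-modules
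\cite[Rapport, 4.9]{SGA}, and its Tate cohomology vanishes. Therefore
\[
\widehat H^0\bigl(G,R\Gamma(Y,\Fp)\bigr)\simeq
\widehat H^0\bigl(G,R\Gamma(Y^G,\Fp)\bigr).
\]
The left-hand side has dimension one. Since $G$ acts trivially on $Y^G$, the
right-hand side has dimension $\sum_i\dim H^i_{\et}(Y^G,\Fp)$.
\end{proof}

\appendix
\section{Homological algebra proofs}

\begin{lemma}\label{lemma: Serre}
Let $\mathcal G$ be a bounded complex on $P=\PP^N$ with coherent cohomology
sheaves in degrees $\geq0$, and let $n\geq0$. There is a closed subset
$\Sigma\subseteq P$ of dimension at most $n$ such that
\[
H^n(P,\mathcal G(-a))\longrightarrow H^n(P\setminus\Sigma,\mathcal G(-a))
\]
is zero for all $a\gg0$.
\end{lemma}

\begin{proof}
Let $\mathbf D=R\mathcal Hom(-,\omega_P[N])$. The sheaf
$\mathcal H^{-j}(\mathbf D\mathcal G)$ has a finite filtration by subquotients of
the sheaves $\mathcal Ext^{N+i-j}(\mathcal H^i\mathcal G,\omega_P)$ with
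$i\geq0$. Its support therefore has dimension at most $j$. So the support
$\Sigma$ of $\tau^{\geq-n}\mathbf D\mathcal G$ has dimension at most $n$.

Dualizing the truncation triangle gives an exact triangle
\[
\mathbf D(\tau^{\geq-n}\mathbf D\mathcal G)\longrightarrow\mathcal G
\longrightarrow\mathbf D(\tau^{<-n}\mathbf D\mathcal G),
\]
whose first term is supported on $\Sigma$. After twisting by $\OO(-a)$, the
$H^n$ of the third term is dual to
$H^{-n}\bigl(P,(\tau^{<-n}\mathbf D\mathcal G)(a)\bigr)$. This group is zero for
$a\gg0$, by Serre vanishing. Hence every class in $H^n(P,\mathcal G(-a))$ comes
from the first term, and vanishes on $P\setminus\Sigma$.
\end{proof}

\begin{lemma}\label{lemma: join}
Let $U\to Y$ be an affine faithfully flat morphism and let $r\geq1$. Let
$U_\bullet$ be the diagram $(I,J)\mapsto U^J$, indexed by the pairs
$\emptyset\neq I\subseteq J\subseteq\{1,\dots,r\}$ ordered as in
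Section~\ref{sec: very free}. Then $H^n(Y,\OO)\to H^n(U_\bullet,\OO)$ is
injective for $n<r$.
\end{lemma}

\begin{proof}
For a non-empty subset $J_0$, the partially ordered set of pairs $(I,J)$ with
$J\subseteq J_0$ is contractible, because
$(I,J)\geq(I,J_0)\leq(J_0,J_0)$. Hence the projection $(I,J)\mapsto J$ is
homotopy cofinal. We may thus compute the derived limit over the non-empty
subsets $J$ alone.

Let $\mathcal A$ be the direct image of $\OO_U$ on $Y$. It follows that
$R\Gamma(U_\bullet,\OO)$ is the hypercohomology on $Y$ of the \v Cech complex
\[
\mathcal C=\Bigl[\bigoplus_{|J|=1}\mathcal A\longrightarrow
\bigoplus_{|J|=2}\mathcal A^{\otimes2}\longrightarrow\cdots\longrightarrow
\mathcal A^{\otimes r}\Bigr].
\]
The fibre of $\OO_Y\to\mathcal C$ is the $r$-th tensor power of the complex
$[\OO_Y\to\mathcal A]$, placed in degrees $0$ and $1$. By faithful flatness,
$\OO_Y\to\mathcal A$ is injective with flat cokernel. So this fibre is
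$(\mathcal A/\OO_Y)^{\otimes r}[-r]$, which has no hypercohomology in degrees
less than $r$.
\end{proof}

\end{document}
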